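\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\nabla_{\!s}}
\newcommand{\dt}{d_\tau}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Jr}{J_n^{\rm reg}}
\newcommand{\Ji}{J_n^{\rm irr}}

\begin{document}
\title{The immersed boundary method for two-phase flows with a moving elastic interface and its first-order convergence}
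\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper analyzes Peskin's fully discrete immersed boundary method for two Navier--Stokes fluids separated by a closed, massless, nonlinearly elastic interface. The interface is unknown, and the viscosity may jump across it. We prove that the method is first-order accurate, without logarithmic factors, in two and three dimensions and on any time interval on which the solution is piecewise smooth. The estimate holds in $L^2(0,T;L^{6/5})$ for the interface position. For the velocity it holds in the same norm if the viscosities are equal, and in $L^2(0,T;H^{-1})$ otherwise. The marker spacing, the width of the discrete delta function and the time step are all proportional to the meshsize, and no stabilization is added. The elastic force is implicit, or explicit in two dimensions. Nothing is assumed about the computed interface, not even that it is free of self-intersections.
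\end{abstract}

\textbf{Keywords}: Navier--Stokes equations, moving interface, immersed boundary method, unfitted mesh, two-phase flow, error estimates

\textbf{AMS subject classification.} 65M12, 65M15, 74F10, 76D05

\section{Introduction}
This paper concerns the accuracy of the immersed boundary (IB) method for two viscous fluids separated by a moving elastic interface. Let $\Omega=(\mathbb R/\mathbb Z)^d$ with $d=2$ or $3$. Let $\Sigma$ be a circle if $d=2$, and a smooth closed connected surface in $\mathbb R^3$ if $d=3$. The interface $\Gamma(t)=X(\Sigma,t)$ encloses a phase $\Omega^-(t)$ and is surrounded by a phase $\Omega^+(t)$. The data are a body force $f$, a viscosity $\mu|_{\Omega^\pm(t)}=\mu^\pm>0$, an elastic energy density $W$ and initial values. The velocity $u$, the pressure $p$ and the position $X$ satisfy
\begin{align}
\partial_tu+u\cdot\nabla u-\nabla\cdot(2\mu\epsilon(u))+\nabla p=f,\quad \nabla\cdot u&=0&&\text{in }\Omega^+(t)\cup\Omega^-(t),\label{pb1}\\
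[(2\mu\epsilon(u)-p\mathbb I)\mathbf n]_\Gamma\,j_X=-\dv_sW'(\gs X),\quad [u]_\Gamma&=0&&\text{on }\Gamma(t),\label{pb2}\\
\partial_tX-u\circ X&=0&&\text{on }\Sigma.\label{pb3}
\end{align}
Here $\epsilon(u)=\frac12(\nabla u+\nabla u^T)$, the unit normal $\mathbf n$ points into $\Omega^+$, $[v]_\Gamma=v^+-v^-$, $\gs$ and $\dv_s$ are the gradient and the divergence on $\Sigma$, and $j_X$ is the area element of $X$.

Problems of this kind are a main reason for using unfitted meshes, but most of the error analysis deals with a given interface. Ji, Wang, Chen and Li \cite{JWCL} proved first-order convergence of an immersed $CR$-$P_0$ element for the planar stationary Stokes problem with a viscosity jump. They regarded that problem as a model for two-phase Navier--Stokes flow, and named nonhomogeneous jumps and three dimensions as the next steps. A pressure-robust version is given in \cite{JW}. For an unknown interface, Fern\'andez, Li and Olshanskii \cite{FLO} recently proved convergence of a semidiscrete cut finite element method of degree at least three for a fluid coupled to an elastic solid. The question addressed here is whether a lowest-order method on a fixed grid keeps its first-order accuracy when it has to compute the interface as well.

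The classical method for \eqref{pb1}--\eqref{pb3} is the IB method of Peskin \cite{P72,P02}. It spreads the elastic force from moving markers to a Cartesian grid with a discrete delta function, and interpolates the velocity back with the same function. A viscosity jump is treated by a smeared indicator function \cite{UT}. First-order accuracy has long been observed in computations; see, e.g., \cite{LP}. For stationary problems with a given interface and a given force, convergence was proved by Mori \cite{Mori} and studied further in \cite{LM,Li,SS}. Tong \cite{Tong} analyzed the dynamics of a planar Hookean string in Stokes flow with a mollified delta function and no grid, either assuming uniform bounds on the regularized string or filtering its high frequencies. Milewski and Peskin \cite{MP} proved convergence for a moving particle with a kernel of fixed width, and described convergence for the fully coupled interface problem as unproved.

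The purpose of this paper is to prove the observed order for the fully discrete coupled method. With meshsize $h$ and time step $\tau=\lambda h$, Theorem~\ref{main} gives
\begin{equation}\label{intro}
\Big(\sum_{t_n\le T}\tau\|X(t_n)-X_h^n\|_{L^{6/5}(\Sigma)}^2+\sum_{t_n\le T}\tau\|u(t_n)-Ru_h^n\|_{\cG'}^2\Big)^{1/2}\le Ch
\end{equation}
for $d=2$ and $d=3$. Here $R$ is a spline reconstruction, $\cG'=L^{6/5}(\Omega)$ if $\mu^+=\mu^-$, and $\cG'=H^{-1}(\Omega)$ otherwise. We know of no earlier first-order estimate for this scheme with a moving massless interface in Navier--Stokes flow, even for $d=2$ and equal viscosities.

The obstacle is that the grid does not resolve the jump of $\nabla u$. The energy error is then only $O(h^{1/2})$, and inverse inequalities do not show that $\gs(X_h-X)$ is uniformly small. The proof has three main ingredients that avoid such a bound. The first is a divergence-free interpolation that removes the kink of a vector field in a strip whose width follows the position error. The second is a duality argument for the moving interface problem. The squared energy error is bounded by the time integral of the position error, which duality bounds in turn. The third is needed when $d=3$, where the energy allows about $h^{-1}$ markers to gather in one cell. This produces a term of exactly critical size. We show that forming such a cluster requires motion through about $|\log h|$ scales, so the term becomes small after averaging in time.

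Several ideas are borrowed. Estimates in a strip around the interface are used in \cite{LMWZ,JWCL}. Relative energies for two-phase flow, and the difficulty caused by a displaced kink, appear in \cite{FH}. The selection of regular markers comes from Lipschitz truncation \cite{AF}, and the logarithmic functional in Lemma~\ref{irr} is in the spirit of \cite{CDL}. Cutting off a vector potential is Hopf's classical device, and the duality argument is of Aubin--Nitsche type.

Section~\ref{s2} collects notation and assumptions, and Section~\ref{s3} states the method. The properties of the IB operators are studied in Section~\ref{s4}. The error estimates are proved in Section~\ref{s5}, and Section~\ref{s6} contains the conclusions.

\section{Preliminaries and notations}\label{s2}
We write $W_p^\theta$ and $H^\theta=W_2^\theta$ for Sobolev--Slobodeckij spaces of scalar or vector functions. The space $W_6^{-1/6}(\Sigma)$ is the dual of $W_{6/5}^{1/6}(\Sigma)$. Norms over $\Omega^+\cup\Omega^-$ are broken norms, and domains are omitted when they are clear. The pairings on $\Omega$ and $\Sigma$ are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$. Functions on $\Omega$ are identified with periodic functions, and $(g)_B$ is the mean of $g$ over a ball $B$. The notation $A\ls B$ means $A\le CB$. The constant may depend on the exact solution, the data, $T$ and the fixed ingredients of the scheme, but not on $h$, $\tau$ or the way the interface cuts the grid.

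Let $V=\{v\in H^1(\Omega)^d:\nabla\cdot v=0\}$, $a(t;v,\phi)=(2\mu\epsilon(v),\epsilon(\phi))$ and $F=\dv_sW'(\gs X)$. The weak form of \eqref{pb1}--\eqref{pb2} is
\begin{equation}\label{weak}
(\partial_tu,v)-(u\otimes u,\nabla v)+a(t;u,v)=(f,v)+\langle F,v\circ X\rangle\qquad\forall v\in V.
\end{equation}
For well-posedness results on problems of this type see \cite{GMS,GKMS,TW}. Here we assume that the solution is piecewise smooth.

\begin{assumption}\label{A1}
$X\in C^\infty(\Sigma\times[0,T])$, and each $X(t)$ is an embedding into $(0,1)^d$. The velocity is continuous, and $u$, $p$, $f$ are $C^\infty$ up to the boundary in each space-time phase.
\end{assumption}

The density $W(s,P)$ is a continuous function of $s\in\Sigma$ and of a linear map $P:T_s\Sigma\to\mathbb R^d$. We suppress $s$. By $W'$ we denote a Borel function that equals $\partial W/\partial P$ where this derivative exists.

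\begin{assumption}\label{A2}
$W$ is $C^\infty$ near the set of all $(s,\gs X(s,t))$. There are $c,C>0$ such that, for all $P$, $Q$ and all $P_0=\gs X(s,t)$,
\begin{gather}
|W'(P)|\le C(1+|P|),\qquad W(Q)\le W(P)+W'(P):(Q-P)+C|Q-P|^2,\label{W1}\\
W(P)\ge W(P_0)+W'(P_0):(P-P_0)+c|P-P_0|^2.\label{W2}
\end{gather}
\end{assumption}

This covers the Hookean density $\frac12|P|^2$ and all smooth uniformly convex densities with bounded Hessian. For $d=2$ it also covers the nonconvex spring density $\frac12(|P|-1)^2$, provided that the exact string is under tension, $|\partial_sX|>1$.

Put $\mathbb A(t)=W''(\gs X(t))$ and define the relative density
\[
\cW(t,P)=W(\gs X(t)+P)-W(\gs X(t))-W'(\gs X(t)):P,
\]
with $\cW'(t,P)=W'(\gs X(t)+P)-W'(\gs X(t))$. By \eqref{W2}, $\mathbb A$ is positive definite. Moreover,
\begin{equation}\label{Wrel}
\begin{gathered}
|P|^2\ls\cW(t,P)\ls|P|^2,\qquad |\cW(t,P)-\cW(t',P)|\ls|t-t'||P|^2,\\
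|\cW'(t,P)|\ls|P|,\qquad|\cW'(t,P)-\mathbb A(t)P|\ls|P|^2 .
\end{gathered}
\end{equation}
For small $P$ this is Taylor's formula. For the other $P$ it follows from \eqref{W1}--\eqref{W2}, since \eqref{W1} implies $|W(P)-W(Q)|\ls(1+|P|+|Q|)|P-Q|$.

Fix $\kappa>0$ with $|X(s,t)-X(s',t)|\ge2\kappa\dist(s,s')$. For some $r_0>0$, the map $\Lambda_t(s,r)=X(s,t)+r\mathbf n(s,t)$ is a diffeomorphism from $\Sigma\times(-r_0,r_0)$ onto a neighborhood of $\Gamma(t)$. Its Piola transform identifies divergence-free fields near $\Gamma(t)$ with fields $(y_s,y_r)$ satisfying $\dv_sy_s+\partial_ry_r=0$. For each tangential field $\Psi(s,r)$, the field $\operatorname{curl}\Psi:=(\partial_r\Psi,-\dv_s\Psi)$ is of this kind.

Let $\cM$ be the Hardy--Littlewood maximal operator on $\Sigma$, which is of weak type $(1,1)$. For Lipschitz $e$ and $q>d-1$ we have
\begin{align}
|e(s)-e(s')|&\ls\dist(s,s')\big(\cM|\gs e|(s)+\cM|\gs e|(s')\big),\label{haj}\\
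|e(s)-e(s')|&\ls\dist(s,s')\big(\cM(|\gs e|^q)(s)\big)^{1/q}.\label{mor}
\end{align}
For \eqref{haj} see \cite{Haj}; \eqref{mor} is Morrey's inequality on a ball centered at $s$.

Test functions will be taken from $\cY(t)=V\cap W_6^2(\Omega^+(t)\cup\Omega^-(t))$. We denote its broken norm by $\|\phi\|_\cY$ and set
\[
[\phi]=\|\phi\|_{W_6^1(\Omega)}^{1/2}\|\phi\|_\cY^{1/2}.
\]

\begin{lemma}\label{ext}
There is a divergence-free $U\in C^\infty(\Omega\times[0,T])$ with $U=u$ on $\Gamma(t)$. For each $\phi\in\cY(t)$ there is $\phi_E\in V\cap W_6^2(\Omega)$ with $\phi_E=\phi$ in $\Omega^+(t)$ and
\[
\|\phi\|_{C^{1,1/2}(\Omega^\pm)}+\|\phi_E\|_{C^{1,1/2}(\Omega)}\ls\|\phi\|_\cY,\qquad
\|\phi\|_{W^1_\infty}+\|\phi_E\|_{W^1_\infty}\ls[\phi].
\]
\end{lemma}
\begin{proof}
Let $(y_s,y_r)$ be the Piola transform of $u$ at $r=0$. Since $\int_\Sigma y_r=0$, the equation $-\Delta_sq=y_r$ has a smooth solution of mean zero. Take $U$ corresponding to $\operatorname{curl}(\chi(r)(\gs q+ry_s))$, where the cutoff $\chi$ equals one near $r=0$.

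Extend $\phi|_{\Omega^+}$ by an operator that is bounded in $W_6^1$ and $W_6^2$ \cite{Stein}. The divergence of the extension has zero trace and zero mean in $\Omega^-$. Remove it with the Bogovskii operator of $\Omega^-$ \cite[Section III.3]{Galdi}. This gives $\|\phi_E\|_{W_6^m(\Omega)}\ls\|\phi\|_{W_6^m(\Omega^+)}$ for $m=1,2$. The bounds are uniform in $t$ if the construction at $t=0$ is transported by the flow of $U$. The Sobolev and Gagliardo--Nirenberg inequalities complete the proof.
\end{proof}

\section{The immersed boundary method}\label{s3}
\subsection{The discrete spaces}
We use the staggered (MAC) grid with $1/h\in\mathbb N$. The component $v_i$ of a grid field is defined on $\mathbb G_i=h\mathbb Z^d+\frac h2\mathbf e_i$. The centered difference and the average over the points $x\pm\frac h2\mathbf e_j$ are denoted by $\partial_j^h$ and $\{\cdot\}_j$. Thus $(\nabla_hv)_{ij}=\partial^h_jv_i$ and its symmetric part $\epsilon_h(v)_{ij}$ are defined on $\mathbb G_{ij}=h\mathbb Z^d+\frac h2(\mathbf e_i+\mathbf e_j)$. Let $(\cdot,\cdot)_h$ and $\|\cdot\|_{0,h}$ be the grid inner product and norm with weight $h^d$, and put
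\[
V_h=\Big\{v:\sum_i\partial_i^hv_i=0\Big\},\qquad\|v\|_{1,h}^2=\|v\|_{0,h}^2+\|\nabla_hv\|_{0,h}^2 .
\]
For $y\in\mathbb G_i$, let $(\Pi\phi)_i(y)$ be the mean of $\phi_i$ over the cell face centered at $y$. Then $\Pi V\subset V_h$.

The interface is discretized on a shape-regular quasi-uniform mesh of $\Sigma$ whose meshsize is comparable to $h$, with any fixed ratio. Let $S_h$ be the space of continuous piecewise linear maps $\Sigma\to\mathbb R^d$. For $d=2$ they are linear in arclength. For $d=3$ they are lifted from an inscribed polyhedron by the closest point projection. The nodes $s_j$ are called markers, their hat functions are $\varphi_j$, and $\mathcal I_h$ is the nodal interpolation.

The kernel $\delta:\mathbb R^d\to\mathbb R$ is any compactly supported Lipschitz function with
\begin{equation}\label{mom}
\sum_{k\in\mathbb Z^d}\delta(x-k)=1,\qquad\sum_{k\in\mathbb Z^d}(x-k)\delta(x-k)=0\qquad\forall x.
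\end{equation}
Peskin's four-point kernel \cite{P02} and tensor B-splines of degree at least one are examples. The IB interpolation is
\[
(Jv)_i(x)=\sum_{y\in\mathbb G_i}v_i(y)\,\delta\big((x-y)/h\big).
\]
Let $R$ be the operator of the same form whose kernel for the $i$th component is the centered B-spline of degree two in $x_i$ and of degree one in the other variables. It is not part of the scheme. The derivative of a B-spline is a difference of B-splines of lower degree. Hence $RV_h\subset V$ (cf.\ \cite{LGLG}), and
\begin{equation}\label{avg}
(Rv,\phi)=(v,\overline\phi)_h,\qquad(\nabla Rv,G)=(\nabla_hv,\overline G)_h,
\end{equation}
where the bars denote means over balls of radius $O(h)$ about the grid points, with nonnegative even weights.

\subsection{The IB method}
Let $\tau=\lambda h$ with $0<\lambda\le1$. We write $t_n=n\tau$, $I_n=[t_{n-1},t_n]$, $u^n=u(t_n)$, $X^n=X(t_n)$ and $\dt v^n=(v^n-v^{n-1})/\tau$.

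The discrete viscosity $\mu_h^n$ is computed from $X_h^n$ on the grids $\mathbb G_{ij}$ by any rule with the following two properties. Its values lie between $\mu^-$ and $\mu^+$. At a grid point farther than $c_\mu h$ from $X_h^n(\Sigma)$, with $c_\mu$ fixed, it equals $\mu^+$ if the winding number of $X_h^n$ about the point is $0$, and $\mu^-$ if it is $\pm1$. Define
\[
a_h^n(v,y)=(2\mu_h^n\epsilon_h(v),\epsilon_h(y))_h,\quad
c_h(z;v,y)=-\sum_{i,j}(\{z_j\}_i\{v_i\}_j,\partial_j^hy_i)_h,\quad
J_nv=\mathcal I_h(Jv\circ X_h^{n-1}).
\]
Starting from $u_h^0=\Pi u^0$ and $X_h^0=\mathcal I_hX^0$, the IB method determines $(u_h^n,X_h^n)\in V_h\times S_h$ from
\begin{gather}
(\dt u_h^n,v)_h+c_h(u_h^{n-1};u_h^n,v)+a_h^{n-1}(u_h^n,v)+\langle W'(\gs X_h^{n^*}),\gs J_nv\rangle=(f^n,v)_h\quad\forall v\in V_h,\label{ib1}\\
\dt X_h^n=J_nu_h^n.\label{ib2}
\end{gather}
We consider two cases.
\begin{itemize}
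\item[(I)] Implicit force: $n^*=n$, $d=2$ or $3$, and $W$ is convex in $P$.
\item[(E)] Explicit force: $n^*=n-1$ and $d=2$.
\end{itemize}
The energy stability of such time discretizations was studied in \cite{NFGK,BGH}.

\begin{remark}
Let $F_j=-\int_\Sigma W'(\gs X_h^{n^*})\gs\varphi_j$ be the elastic force on marker $j$. The fourth term in \eqref{ib1} is minus the grid inner product of $v$ with the usual spread force $\sum_jF_jh^{-d}\delta((X_h^{n-1}(s_j)-\cdot)/h)$. The discrete pressure is the multiplier for the constraint $u_h^n\in V_h$.
\end{remark}

Summation by parts gives, for $z,v\in V_h$,
\begin{equation}\label{korn}
c_h(z;v,v)=0,\qquad a_h^n(v,v)\ge\min(\mu^+,\mu^-)\|\nabla_hv\|_{0,h}^2 .
\end{equation}
After $X_h^n$ is eliminated, each step is therefore an equation for $u_h^n$ with a continuous strongly monotone operator, and it has a unique solution.

\section{Properties of the IB operators}\label{s4}
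The operators $J_n$ depend on the computed interface, so we study them under an induction hypothesis. Define the errors $w^n=u_h^n-\Pi u^n\in V_h$ and $e^n=X_h^n-X^n$, and put
\begin{gather*}
\beta_n=h+\|e^{n-1}\|_{L^{6/5}},\qquad D_n=\|w^n\|_{1,h}^2+\tau\|\dt w^n\|_{0,h}^2,\\
E_N=\max_{0\le n\le N}\big(\|w^n\|_{0,h}^2+\|\gs e^n\|_{L^2}^2\big)+\sum_{n=1}^N\tau D_n .
\end{gather*}
For $N\ge1$ with $t_N\le T$ and a number $K\ge1$, the hypothesis is
\begin{equation}\label{H}
E_{N-1}\le Kh,\qquad\max_{0\le n\le N-1}\|e^n\|_{L^1}\le Kh^{3/4}.
\end{equation}
It will be verified in Theorem~\ref{main}. Until then we assume \eqref{H}, $1\le n\le N$, and $h\le h_0(K,\lambda)$ with $h_0$ sufficiently small. \emph{Constants written as $C$, $O(\cdot)$ or $\ls$ do not depend on $K$, $\lambda$ or $N$.}

By \eqref{H}, $\|e^{n-1}\|_{H^1}\ls Kh^{1/2}$. We apply the inverse inequality to $X_h^{n-1}-\mathcal I_hX^{n-1}$ and use $\|e\|_{L^{6/5}}\le\|e\|_{L^1}^{4/5}\|e\|_{L^6}^{1/5}$. This gives
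\begin{equation}\label{H2}
\|e^{n-1}\|_{W_q^1}\le h^{0.49}\quad\text{with }q=2.01,\qquad\beta_n\le h^{2/3}.
\end{equation}

Fix a constant $c_0$ that is large compared with the supports of the kernels. For a grid field $v$, let $g_v(x)$ be the largest value of $|v|$ and $|\nabla_hv|$ at grid points within distance $c_0h$ of $x$. Then $\|g_v\|_{L^2}\ls\|v\|_{1,h}$. In sums over $r$, the radius runs through $h,2h,4h,\dots$.

\begin{lemma}\label{grid}
The operators $J\Pi$ and $R\Pi$ reproduce affine functions. The Lipschitz constant of $J\Pi\phi$ or $R\Pi\phi$ on a ball is at most $C$ times that of $\phi$ on the ball enlarged by $c_0h$. Moreover, $|Rv|+|\nabla Rv|+|\nabla Jv|\ls g_v$, and if $h+|x-x'|\le\varrho\le\frac14$, then
\begin{align}
|Jv(x)-Rv(x')|&\ls\sum_{r\le4\varrho}r\big((g_v)_{B(x,r)}+(g_v)_{B(x',r)}\big),\label{ch1}\\
|Jv(x)|&\ls\sum_{r\le1}r\,(g_v)_{B(x,r)}.\label{ch2}
\end{align}
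\end{lemma}
\begin{proof}
The first claim follows from \eqref{mom}. Since constants are reproduced, we may subtract a nearby grid value from each $v_i$. This bounds $\nabla Jv$ and $\nabla Rv$ by the local maximum of $|\nabla_hv|$, and gives the Lipschitz bounds. It also shows that $Jv(x)$ and $Rv(x)$ differ from $(Rv)_{B(x,h)}$ by at most $Ch(g_v)_{B(x,h)}$. If $B(x',r/2)\subset B(x,r)$, Poincar\'e's inequality gives $|(Rv)_{B(x',r/2)}-(Rv)_{B(x,r)}|\ls r(g_v)_{B(x,r)}$. Summing along chains of balls yields \eqref{ch1} and \eqref{ch2}.
\end{proof}

\subsection{A strip adapted to the position error}
Let $c_1=c_\mu+2c_0$ and
\[
\mathcal O_n=\bigcup_{s\in\Sigma}B\big(X^{n-1}(s),\,|e^{n-1}(s)|+c_1h\big).
\]
This set contains the $c_1h$-neighborhood of every surface $(X^{n-1}+\theta e^{n-1})(\Sigma)$, $0\le\theta\le1$. A strip of constant width containing $\mathcal O_n$ would be too large, so we let the width vary.

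\begin{lemma}\label{strip}
There is $b=b_n\in C^\infty(\Sigma)$ such that $\mathcal O_n\subset\{\Lambda_t(s,r):|r|\le b(s)\}$ for all $t\in I_n$, and
\[
h+|e^{n-1}|\le b\ls h^{0.49},\qquad|\gs b|+b|\gs^2b|\ls1,\qquad\|b\|_{L^{6/5}}\ls\beta_n,\qquad\int_\Sigma b^3\ls\tau\beta_n .
\]
\end{lemma}
\begin{proof}
Put $\varrho=|e^{n-1}|+(c_1+\|\partial_tX\|_{L^\infty})h$ and
\[
b_0(s)=\max_{s'\in\Sigma}\big(2\varrho(s')-\kappa\dist(s,s')\big).
\]
This function is $\kappa$-Lipschitz, and $2\varrho\le b_0\ls h^{0.49}$ by \eqref{H2}. Let $x=\Lambda_t(s,r)\in\mathcal O_n$. Then $|x-X(s',t)|\le\varrho(s')$ for some $s'$. Hence $|r|\le\varrho(s')$ and $2\kappa\dist(s,s')\le2\varrho(s')$, so $|r|\le b_0(s)$.

If $b_0(s)>2\varrho(s)$, then $|e^{n-1}(s)-e^{n-1}(s')|>\frac\kappa2\dist(s,s')$ for some $s'$. By \eqref{mor}, \eqref{H2} and the weak type inequality, these points $s$ form a set of measure $O(h^{0.98})$. Therefore
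\[
\|b_0\|_{L^{6/5}}\ls\beta_n+h^{0.49}(h^{0.98})^{5/6}\ls\beta_n,\qquad
\int_\Sigma b_0^3\le\|b_0\|_{L^{6/5}}^{6/5}\|b_0\|_{L^\infty}^{9/5}\ls\beta_nh^{2/15+0.882}\le\tau\beta_n .
\]
Finally, let $\Delta$ be the regularized distance \cite[Chapter VI]{Stein} from the closed set $\{(s,r):r\ge b_0(s)\}\subset\mathbb R^{d+1}$. It is comparable to the distance and satisfies $|\nabla^k\Delta|\ls\Delta^{1-k}$. Since $b_0$ is Lipschitz, $\Delta(s,0)$ is comparable to $b_0(s)$. We take $b=C\Delta(\cdot,0)$ with $C$ such that $b\ge b_0$.
\end{proof}

Let $\mathcal S_n$ be the set of points of all grids that lie within distance $c_1h$ of $\{\Lambda_t(s,r):|r|\le2b(s),\ t\in I_n\}$. Since $b\ge h$ is Lipschitz,
\begin{equation}\label{Sn}
h^d\,\#\mathcal S_n\ls\int_\Sigma b\ls\beta_n.
\end{equation}
The $c_1h$-neighborhood of a grid point outside $\mathcal S_n$ stays in one phase during $I_n$. At such a point $\mu_h^{n-1}$ is the viscosity of that phase, because the homotopy $X^{n-1}+\theta e^{n-1}$ preserves the winding number. Also, $|X_h^{n-1}(s_j)-X(s,t)|\ls b(s)$ for $s\in\operatorname{supp}\varphi_j$ and $t\in I_n$. Since $u$ is Lipschitz, Lemma~\ref{grid} gives
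\begin{equation}\label{pw}
|J_nv-Rv\circ X(t)|\ls b\,\|g_v\|_{L^\infty},\qquad|J_n\Pi u^n-\dt X^n|\ls b\qquad\text{on }\Sigma .
\end{equation}

\subsection{A corrected interpolation}
If $\phi$ has a kink on $\Gamma(t)$, then $\gs J_n\Pi\phi$ may contain grid oscillations of size one. The following correction removes the kink wherever a marker can sample it.

\begin{lemma}\label{corr}
Let $t\in I_n$ and $\phi\in\cY(t)$. There is $z_h\in V_h$ such that $z_h$ and $\nabla_hz_h$ vanish outside $\mathcal S_n$ and
\begin{gather}
\|g_{z_h}\|_{L^\infty}\ls[\phi],\qquad\|z_h\|_{1,h}+\tau^{-1/2}\|z_h\|_{0,h}\ls\beta_n^{1/2}[\phi],\label{z1}\\
\big\|\gs\big(J_n(\Pi\phi-z_h)-\phi\circ X(t)\big)\big\|_{L^2}\ls\big(\beta_n^{1/2}+\|\gs e^{n-1}\|_{L^2}\big)\|\phi\|_\cY.\label{z2}
\end{gather}
\end{lemma}
\begin{proof}
Let $y=(y_s,y_r)$ be the Piola transform of $\phi-\phi_E$. It is divergence-free, vanishes at $r=0$ and has Lipschitz constant $O([\phi])$. Hence $\Psi(s,r)=\int_0^ry_s(s,r')\,dr'$ satisfies
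\[
\operatorname{curl}\Psi=y,\qquad|\Psi|\ls r^2[\phi],\qquad|y|+|\nabla\Psi|\ls|r|[\phi].
\]
Let $\theta=\theta_0(r/b(s))$, where $\theta_0\in C_0^\infty(-2,2)$ equals one on $[-1,1]$. Then $|\nabla^k\theta|\ls b^{-k}$ for $k\le2$. Let $z\in V$ be the field whose Piola transform is
\[
\operatorname{curl}(\theta\Psi)=\theta y+(\Psi\,\partial_r\theta,\,-\Psi\cdot\gs\theta).
\]
It is supported in $|r|\le2b$, and $|z|\ls b[\phi]$, $|\nabla z|\ls[\phi]$. Put $z_h=\Pi z$. Then $\|z_h\|_{0,h}^2\ls[\phi]^2\int_\Sigma b^3$, so \eqref{z1} follows from Lemma~\ref{strip} and \eqref{Sn}.

On $\mathcal O_n$ we have $\phi-z=\phi_E$, and thus $J_n(\Pi\phi-z_h)=J_n\Pi\phi_E$. Normalize $\|\phi\|_\cY=1$. Consider an element $\omega$ of $\Sigma$ with a vertex $s_0$, and let $l$ be the affine Taylor polynomial of $\phi_E$ at $X(s_0,t)$. The set $X_h^{n-1}(\omega)$ lies in $B(X(s_0,t),Cb(s_0))$. By Lemma~\ref{grid}, on this ball $J\Pi\phi_E=l+\zeta$, where $\zeta$ has Lipschitz constant $O(b(s_0)^{1/2})$. Since $\mathcal I_h$ reproduces $l\circ X_h^{n-1}$, the gradient in \eqref{z2} is bounded on $\omega$ by
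\[
|\gs(l\circ X_h^{n-1}-\phi_E\circ X(t))|+|\gs\mathcal I_h(\zeta\circ X_h^{n-1})|\ls b^{1/2}+\max_\omega|\gs e^{n-1}| .
\]
Since $e^{n-1}$ differs from an element of $S_h$ by $O(h)$ in $W^1_\infty$, the last maximum is at most $C(h+(|\gs e^{n-1}|)_\omega)$. Squaring and integrating proves \eqref{z2}.
\end{proof}

The next inverse inequality is needed only in case (E).

\begin{lemma}\label{inv}
If $d=2$, then $\|\partial_sJ_nv\|_{L^2}^2\ls Kh^{-1}\|v\|_{1,h}^2$.
\end{lemma}
\begin{proof}
Write $Y=X_h^{n-1}$. If $Y(s)$ and $Y(s')$ lie in one closed grid cell $Q$, then
\[
2\kappa\dist(s,s')\le Ch+\dist(s,s')^{1/2}(Kh)^{1/2}.
\]
So $Y^{-1}(Q)$ has measure $O(Kh)$, and $\int_{Y^{-1}(Q)}|\partial_sY|^2\ls Kh$. In one dimension $\mathcal I_h$ does not increase the $H^1$ seminorm. Hence
\[
\|\partial_sJ_nv\|_{L^2}^2\ls\sum_Q\sup_Qg_v^2\int_{Y^{-1}(Q)}|\partial_sY|^2\ls Kh^{-1}\|v\|_{1,h}^2.\qedhere
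\]
\end{proof}

\subsection{The velocity of the regular markers}
For a set $P$ of markers put $m(P)=h^{d-1}\#P$ and $\|y\|_{\ell^1(P)}=h^{d-1}\sum_{j\in P}|y_j|$. We call marker $j$ \emph{regular at step $n$} if $\cM|\gs e^{n-1}|(s)\le\delta_0$ for some $s$ with $\dist(s,s_j)\le h$. Here $\delta_0$ is a small fixed constant. Let $\cN_n$ be the set of these markers, and split
\[
J_nv=\Jr v+\Ji v,\qquad\Jr v=\sum_{j\in\cN_n}Jv(X_h^{n-1}(s_j))\,\varphi_j .
\]
The maximal inequality and \eqref{H} give
\begin{equation}\label{few}
m(\cN_n^c)\ls Kh.
\end{equation}
On the elements near a regular marker $|\gs e^{n-1}|\ls1$, by the last step in the proof of Lemma~\ref{corr}. So \eqref{haj} shows, for $\delta_0$ small, that
\[
|e^{n-1}(s_i)-e^{n-1}(s_j)|\le\kappa\dist(s_i,s_j)+Ch\qquad\forall i,j\in\cN_n.
\]
Now let $P\subset\cN_n$, $\ell\ge h$ and $t\in[0,T]$, and let $Y_j$ be any points with
\begin{equation}\label{near}
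|Y_j-X(s_j,t)-e^{n-1}(s_j)|\ls\ell\qquad\forall j\in P.
\end{equation}
Then $|Y_i-Y_j|\ge\kappa\dist(s_i,s_j)-C\ell$, and consequently
\begin{equation}\label{count}
m(\{j\in P:|Y_j-x|<r\})\ls\min\big((r+\ell)^{d-1},m(P)\big)\qquad\forall x,\ r.
\end{equation}

\begin{lemma}\label{reg}
For $v\in V_h$ and $t\in I_n$,
\begin{equation}\label{tr}
\|\Jr v-Rv\circ X(t)\|_{L^1}\ls\beta_n^{1/2}\|v\|_{1,h},\qquad
\|\Ji v\|_{L^1}\ls\begin{cases}h^{1/2}\|v\|_{1,h},&d=2,\\ Kh^{1/2}\|v\|_{1,h},&d=3.\end{cases}
\end{equation}
If $d=3$ and \eqref{near} holds, then
\begin{equation}\label{pot}
\|Jv(Y_j)\|_{\ell^1(P)}\ls\big(\ell h^{-1/2}m(P)^{1/2}+m(P)^{3/4}\big)\|v\|_{1,h}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{count} and Fubini's theorem,
\begin{equation}\label{fub}
h^{d-1}\sum_{j\in P}(g_v^2)_{B(Y_j,r)}\ls r^{-d}\min\big((r+\ell)^{d-1},m(P)\big)\|v\|_{1,h}^2 .
\end{equation}
For $d=3$, \eqref{ch2} and the Cauchy--Schwarz inequality therefore bound the left side of \eqref{pot} by
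\[
Cm(P)^{1/2}\sum_{r\le1}r^{-1/2}\big(\ell+\min(r,m(P)^{1/2})\big)\|v\|_{1,h}.
\]
Summing the geometric series gives \eqref{pot}.

By \eqref{ch2}, $\|Jv\|_{L^\infty}$ is at most $C|\log h|\|v\|_{1,h}$ for $d=2$ and $Ch^{-1/2}\|v\|_{1,h}$ for $d=3$. With \eqref{few} this proves the second estimate in \eqref{tr}.

For the first one, put $Y_j=X_h^{n-1}(s_j)$ and write
\[
\Jr v-Rv\circ X=\sum_{j\in\cN_n}\varphi_j\,\big(Jv(Y_j)-Rv\circ X\big)-\sum_{j\notin\cN_n}\varphi_j\,Rv\circ X .
\]
The $L^1$ norm of the second sum is at most $C(Kh)^{3/4}\|Rv\|_{L^4(\Gamma)}\ls h^{1/2}\|v\|_{1,h}$. In the first sum we apply \eqref{ch1} with $\varrho=Cb(s)$. For each $r$ we use the Cauchy--Schwarz inequality, \eqref{fub} with $\ell=h$, and the analogous bound $\int_\Sigma(g_v^2)_{B(X(s,t),r)}\,ds\ls r^{-1}\|v\|_{1,h}^2$. The resulting factor in front of $\|v\|_{1,h}$ is
\[
\sum_rr^{1/2}\big|\{s:Cb(s)\ge r\}\big|^{1/2}\ls\sum_rr^{1/2}\min\big(1,(\beta_n/r)^{3/5}\big)\ls\beta_n^{1/2},
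\]
where we used Chebyshev's inequality and Lemma~\ref{strip}.
\end{proof}

\subsection{The velocity of the irregular markers}
For $d=3$, the factor $K$ in \eqref{tr} would allow the induction to close only on a short time interval. We now remove it by averaging in time. Let
\[
\cZ=L^2(0,T;W_6^{5/6}(\Sigma))\cap H^1(0,T;W_6^{-1/6}(\Sigma)).
\]
Since $W_6^\theta(\Sigma)\subset L^\infty(\Sigma)$ for $\theta>1/3$, interpolation gives
\begin{equation}\label{Zi}
\|\psi\|_{L^\infty}\ls\|\psi\|_{W_6^{-1/6}}^{1/3}\|\psi\|_{W_6^{5/6}}^{2/3},\qquad
\|\psi\|_{L^\infty}\ls\|\psi\|_{L^6}^{1/2}\|\psi\|_{W_6^{5/6}}^{1/2}.
\end{equation}
The time traces of $\cZ$ lie in the Besov space $B^{1/3}_{6,2}\subset L^6$. Hence
\begin{equation}\label{Ze}
\cZ\subset C([0,T];L^6(\Sigma))\cap L^4(0,T;L^\infty(\Sigma)).
\end{equation}

\begin{lemma}\label{irr}
For all $\psi\in\cZ$,
\[
\Big|\sum_{n=1}^N\int_{I_n}\langle\psi(t),\Ji w^n\rangle\,dt\Big|\ls\Big(h+h^{1/2}\Big(\sum_{n=1}^N\tau\|w^n\|_{1,h}^2\Big)^{1/2}\Big)\|\psi\|_\cZ .
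\]
\end{lemma}
\begin{proof}
For $d=2$ this follows from \eqref{tr}, so let $d=3$. A \emph{window} is a block of steps $n_0\le n\le n_1$ with $n_1\le N-1$ and with total duration between $\frac12h^{0.49}$ and $h^{0.49}$. Fix a window and put $\alpha=\sum_{n=n_0}^{n_1}\tau\|w^n\|_{1,h}$. By \eqref{H}, $\alpha\le(Kh^{1.49})^{1/2}\le h^{0.74}$. We claim that
\begin{equation}\label{win}
\Big\|\sum_{n=n_0}^{n_1}\tau\Ji w^n\Big\|_{L^1}\ls h^{1/2}\alpha+(Kh)^{3/2}.
\end{equation}

\emph{Step 1: path lengths.} Let $y_j^n=(J_nw^n)(s_j)$. By \eqref{ib2}, \eqref{pw} and $b\ls h^{0.49}$,
\begin{equation}\label{path}
e^n(s_j)-e^{n_0-1}(s_j)=\sum_{k=n_0}^n\tau y_j^k+O(h^{0.98}),\qquad n_0\le n\le n_1.
\end{equation}
Split $\sum_{k=n_0}^n\tau|y_j^k|=Z_j^n+\widetilde Z_j^n$, where $Z_j^n$ collects the steps $k$ with $j\in\cN_k$ and $\widetilde Z_j^n$ collects the others. Both vanish for $n=n_0-1$. With $\ell_0=h^{0.55}$ and $\ell_1=h^{0.52}$, define
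\[
Q_0=\cN_{n_0}^c,\qquad Q_1=\{j:Z_j^{n_1}>\ell_0\},\qquad Q_2=\{j\notin Q_0\cup Q_1:\widetilde Z_j^{n_1}>\ell_1\}.
\]
Apply \eqref{pot} with $\ell=h$ at each step. A nonempty set of markers has $m\ge h^2$, so
\begin{equation}\label{Zreg}
\|Z^{n_1}\|_{\ell^1(P)}\ls m(P)^{3/4}\alpha\qquad\text{for every set }P.
\end{equation}
Taking $P=Q_1$ gives $m(Q_1)\ls(\alpha/\ell_0)^4\le h^{0.02}\alpha$.

\emph{Step 2: the logarithmic gain.} Let $L=|\log h|$ and
\[
P_n=\{j\notin\cN_n\cup Q_0\cup Q_1:\widetilde Z_j^{n-1}\le\ell_1\},\qquad
\Phi=h^2\sum_{n=n_0}^{n_1}\sum_{j\in P_n}\frac{\tau|y_j^n|}{\ell_0+\widetilde Z_j^{n-1}} .
\]
Divide $P_n$ into $O(L)$ classes according to $\ell\le\ell_0+\widetilde Z_j^{n-1}<2\ell$, where $\ell=\ell_0,2\ell_0,4\ell_0,\dots$. By \eqref{few}, their masses $m_\ell$ satisfy $\sum_\ell m_\ell\ls Kh$. A marker in class $\ell$ belongs to $\cN_{n_0}$, and \eqref{path} shows that
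\[
X_h^{n-1}(s_j)=X^{n-1}(s_j)+e^{n_0-1}(s_j)+O(\ell).
\]
This is \eqref{near} for step $n_0$. Thus \eqref{pot} and the Cauchy--Schwarz inequality over the classes give
\begin{equation}\label{Phi}
\begin{aligned}
\Phi&\ls\sum_{n=n_0}^{n_1}\tau\|w^n\|_{1,h}\sum_\ell\big(h^{-1/2}m_\ell^{1/2}+\ell^{-1}m_\ell^{3/4}\big)\\
&\ls\alpha\big((KL)^{1/2}+\ell_0^{-1}(Kh)^{3/4}\big)\ls\alpha(KL)^{1/2}.
\end{aligned}
\end{equation}
For $j\in Q_2$, consider its terms in $\Phi$ up to and including the first step at which $\widetilde Z_j^n>\ell_1$. Since $x\ge\log(1+x)$, their sum is at least $\log(\ell_1/\ell_0)=0.03L$. Hence $m(Q_2)\ls\Phi/L$, and $Q=Q_0\cup Q_1\cup Q_2$ satisfies
\begin{equation}\label{mQ}
m(Q)\ls Kh+\alpha(K/L)^{1/2}\ls h^{0.74}.
\end{equation}

\emph{Step 3: proof of \eqref{win}.} Let $\xi_j$ be the nodal values of the function in \eqref{win}. Outside $Q$ we have, by \eqref{Phi},
\[
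\|\xi\|_{\ell^1(Q^c)}\le\|\widetilde Z^{n_1}\|_{\ell^1(Q^c)}\le2\ell_1\Phi\ls h^{1/2}\alpha .
\]
On $Q$ we use the cancellation in time. With $\eta=e^{n_1}-e^{n_0-1}$, \eqref{path} gives $|\xi_j|\le|\eta(s_j)|+Z_j^{n_1}+\ell_1$. By \eqref{Zreg} and \eqref{mQ}, $\|Z^{n_1}\|_{\ell^1(Q)}\ls h^{1/2}\alpha$.

Let $\zeta$ be the piecewise linear function with nodal values $(|\eta(s_j)|-3\ell_1)_+$. By \eqref{path} these values vanish outside $Q$, so the support of $\zeta$ has the small measure $O(m(Q))$. Its nodal differences are bounded by those of $\eta$, so $\|\gs\zeta\|_{L^2}\ls(Kh)^{1/2}$. The Sobolev inequality $\|\zeta\|_{L^2}\ls\|\gs\zeta\|_{L^1}$ on the surface $\Sigma$ then yields $\|\zeta\|_{L^1}\ls m(Q)(Kh)^{1/2}$. Therefore
\[
\|\xi\|_{\ell^1(Q)}\ls h^{1/2}\alpha+m(Q)(Kh)^{1/2}\ls\big(1+KL^{-1/2}\big)h^{1/2}\alpha+(Kh)^{3/2}.
\]
This proves \eqref{win}, because $L\ge K^2$ for small $h$.

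\emph{Step 4: summation.} Divide $(0,t_N)$ into windows and a last interval of length at most $2h^{0.49}$. Let $\overline\psi$ be the time average of $\psi$ on each window, and zero on the last interval. On the windows we use the first inequality in \eqref{Zi} and Poincar\'e's inequality in time. On the last interval we use \eqref{Ze}. This gives
\[
\|\psi-\overline\psi\|_{L^2(0,t_N;L^\infty)}\ls(h^{0.49/3}+h^{0.49/4})\|\psi\|_\cZ\ls K^{-1}\|\psi\|_\cZ.
\]
By \eqref{tr}, the contribution of $\psi-\overline\psi$ has the required bound. By \eqref{win}, the contribution of $\overline\psi$ is at most
\[
Ch^{1/2}\|\psi\|_{L^2(0,T;L^\infty)}\Big(\sum_{n=1}^N\tau\|w^n\|_{1,h}^2\Big)^{1/2}+C(Kh)^{3/2}h^{-0.49}\|\psi\|_{L^1(0,T;L^\infty)} .
\]
Since $K^{3/2}h^{1.01}\le h$, the proof is complete.
\end{proof}

\section{Analysis of the IB method}\label{s5}
We keep the hypothesis \eqref{H} and measure the position error by
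\[
\cA_N=h+\sum_{n=1}^N\tau\beta_n,\qquad\cB_N=\Big(\sum_{n=1}^N\tau\beta_n^2\Big)^{1/2}.
\]
An energy estimate will give $E_N\ls\cA_N$, and duality will give $\cB_N\ls\cA_N$. The second inequality is of Gronwall type.

\subsection{The error equations}
\begin{lemma}\label{erreq}
For all $v\in V_h$,
\begin{multline}\label{ee}
(\dt w^n,v)_h+c_h(u_h^{n-1};w^n,v)+c_h(w^{n-1};\Pi u^n,v)+a_h^{n-1}(w^n,v)\\
+\langle\cW'(t_{n^*},\gs e^{n^*}),\gs J_nv\rangle=\mathcal R_n(v)+\langle F^{n^*},J_nv-Rv\circ X^{n^*}\rangle,
\end{multline}
where $|\mathcal R_n(v)|\ls\beta_n^{1/2}\|v\|_{1,h}$. The whole right-hand side is also bounded by $C\beta_n\|g_v\|_{L^\infty}$. Furthermore, for $t\in I_n$,
\begin{equation}\label{kin}
\|\dt e^n-Rw^n\circ X(t)-\Ji w^n\|_{L^1}\ls\beta_n+(\beta_nD_n)^{1/2},\qquad\|\dt e^n\|_{L^1}\ls\beta_n+D_n^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Subtract \eqref{weak}, taken at time $t_{n^*}$ and tested with $Rv$, from \eqref{ib1}. By \eqref{avg} we obtain \eqref{ee} with $\mathcal R_n(v)=(G_0,v)_h+(G_1,\nabla_hv)_h$, where
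\begin{align*}
G_0&=\overline{\partial_tu-f}-\dt\Pi u^n+f^n,\\
(G_1)_{ij}&=\overline{2\mu\epsilon(u)_{ij}-u_iu_j}-2\mu_h^{n-1}\epsilon_h(\Pi u^n)_{ij}+\{(\Pi u^{n-1})_j\}_i\{(\Pi u^n)_i\}_j .
\end{align*}
These functions are bounded, because $u$ is Lipschitz in space and time. Outside $\mathcal S_n$ they are $O(h)$ by Taylor's formula. The bounds on the right-hand side follow from \eqref{Sn} and \eqref{pw}. Finally, $\dt e^n=J_nw^n+(J_n\Pi u^n-\dt X^n)$, so \eqref{kin} follows from \eqref{pw}, \eqref{tr} and the trace inequality.
\end{proof}

\subsection{The energy estimate}
\begin{lemma}\label{energy}
There is a constant $c_*>0$, independent of $K$, such that $E_N\ls\cA_N$ holds in case (I), and in case (E) if $\lambda K\le c_*$.
\end{lemma}
\begin{proof}
Let $z_h$ be given by Lemma~\ref{corr} for $\phi=u^n$ and $t=t_n$. We test \eqref{ee} with
\[
v=w^n+z_h=u_h^n-(\Pi u^n-z_h).
\]
Put $H_n=\int_\Sigma\cW(t_n,\gs e^n)$, which is comparable to $\|\gs e^n\|_{L^2}^2$. Since $\dt X^n=u^n\circ X^n+O(\tau)$ in $W^1_\infty$, \eqref{ib2} and \eqref{z2} give
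\begin{equation}\label{Jv}
\|\gs(J_nv-\dt e^n)\|_{L^2}^2\ls\beta_n+H_{n-1}.
\end{equation}
We use convexity in case (I) and \eqref{W1} in case (E), and change the time argument of $\cW$ by \eqref{Wrel}. This yields
\[
\dt H_n\le\langle\cW'(t_{n^*},\gs e^{n^*}),\gs\dt e^n\rangle+C(H_n+H_{n-1})+C\vartheta\tau\|\gs\dt e^n\|_{L^2}^2,
\]
with $\vartheta=0$ in case (I) and $\vartheta=1$ in case (E). By \eqref{Jv}, \eqref{Wrel} and Lemma~\ref{inv},
\[
\dt H_n\le\langle\cW'(t_{n^*},\gs e^{n^*}),\gs J_nv\rangle+C(\beta_n+H_n+H_{n-1})+C\vartheta\lambda K\|v\|_{1,h}^2 .
\]
For the fluid terms, \eqref{korn} and \eqref{z1} give, with some $c>0$,
\begin{align*}
(\dt w^n,v)_h&\ge\tfrac12\dt\|w^n\|_{0,h}^2+\tfrac\tau4\|\dt w^n\|_{0,h}^2-C\beta_n,\\
a_h^{n-1}(w^n,v)&\ge c\|\nabla_hw^n\|_{0,h}^2-C\beta_n,\\
|c_h(u_h^{n-1};w^n,v)|&=|c_h(w^{n-1}+\Pi u^{n-1};w^n,z_h)|\ls(\|w^{n-1}\|_{0,h}+\beta_n^{1/2})\|w^n\|_{0,h},\\
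|c_h(w^{n-1};\Pi u^n,v)|&\ls\|w^{n-1}\|_{0,h}(\|w^n\|_{1,h}+\beta_n^{1/2}).
\end{align*}
On the right of \eqref{ee}, the contribution of $z_h$ is $O(\beta_n)$. By \eqref{tr} and $|F^{n^*}-F(t)|\ls\tau$, the contribution of $w^n$ is
\[
\frac1\tau\int_{I_n}\langle F(t),\Ji w^n\rangle\,dt+O(\beta_n^{1/2}\|w^n\|_{1,h}).
\]
Multiply by $\tau$ and sum over $n\le k$, where $k\le N$. The hypothesis \eqref{H} also holds with $k$ in place of $N$, so Lemma~\ref{irr} applies with $\psi=F$. Using Young's inequality, the smallness of $\vartheta\lambda K$, $w^0=0$ and $H_0\ls h^2$, we find
\[
\|w^k\|_{0,h}^2+H_k+\sum_{n=1}^k\tau D_n\ls\cA_N+\sum_{n=1}^k\tau\big(\|w^n\|_{0,h}^2+H_n\big).
\]
The discrete Gronwall inequality completes the proof.
\end{proof}

\subsection{The dual problem}
Let $\cL(t)=-\dv_s(\mathbb A(t)\gs\,\cdot\,)$. Put $\cG=L^6(\Omega)^d$ if $\mu^+=\mu^-$, and $\cG=H^1(\Omega)^d$ otherwise. The dual problem is to find $\phi(t)\in V$ and $\psi(t)$, both zero at $t=T$, such that
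\begin{equation}\label{dual}
\begin{aligned}
-(v,\partial_t\phi)+a(t;v,\phi)-(v,2\epsilon(\phi)u)-\langle\psi,v\circ X\rangle&=(g,v)\qquad\forall v\in V,\\
-\partial_t\psi+\cL(\phi\circ X)&=\gamma .
\end{aligned}
\end{equation}
This is not the full adjoint of the linearized problem. The terms that come from moving the interface are left out, and will be absorbed by the Gronwall argument.

We use three standard results. All constants in them are uniform in $t$, by Assumption~\ref{A1}.
\begin{itemize}
\item[(P1)] \emph{Regularity for the Stokes transmission problem} \cite{ADN}. If $\phi\in V$ satisfies $a(t;\phi,v)+(\phi,v)=(g,v)+\langle\psi,v\circ X\rangle$ for all $v\in V$, then
\[
\|\phi\|_{W_p^{2+k}(\Omega^+\cup\Omega^-)}\ls\|g\|_{W_p^k(\Omega)}+\|\psi\|_{W_p^{1+k-1/p}(\Sigma)}\qquad\text{for }k=0,1,\ p=2,6 .
\]
We write $\phi=S(t)\psi$ when $g=0$.
\item[(P2)] \emph{Reduction to the interface} \cite{HW}. The boundary integral operators of the Stokes system are classical pseudodifferential operators. Consequently $M(t)\psi=(S(t)\psi)\circ X$ is a smooth family of such operators, of order $-1$. The principal symbol comes from the problem in two half-spaces. For $\xi$ tangent to $\Gamma(t)$ it is the positive definite matrix
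\[
\big(j_X(\mu^++\mu^-)|\xi|\big)^{-1}\big(\mathbb I+\mathbf n\otimes\mathbf n+|\xi|^{-2}\xi\otimes\xi\big)^{-1}.
\]
\item[(P3)] \emph{Maximal regularity.} Let $\mathcal P(t)$ be a smooth family of classical matrix pseudodifferential operators of order one on $\Sigma$ whose principal symbols have only positive eigenvalues. Then $-\partial_t+\mathcal P$ is an isomorphism from $\{\psi\in\cZ:\psi(T)=0\}$ onto $L^2(0,T;W_6^{-1/6})$, and the same holds uniformly on the intervals $(t,T)$. For fixed $t$ this follows from the bounded $H^\infty$-calculus \cite[Section 4]{BSS} and \cite{DV}. It extends to continuous families with a fixed domain by \cite{PS}.
\end{itemize}
A product of two symmetric positive definite matrices has positive eigenvalues. Hence (P3) applies to $\mathcal P=\cL M$.

\begin{lemma}\label{dualreg}
For $g\in L^2(0,T;\cG)$ and $\gamma\in L^2(0,T;W_6^{-1/6})$, problem \eqref{dual} has a solution with
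\[
\|\phi\|_{L^2(0,T;\cY)}+\|\phi\|_{L^\infty(0,T;W_6^1)}+\|\partial_t\phi\|_{L^2(0,T;L^2)}+\|\psi\|_\cZ\ls\|g\|_{L^2(0,T;\cG)}+\|\gamma\|_{L^2(0,T;W_6^{-1/6})}.
\]
The same bound holds for $[\phi]$ in $L^4(0,T)$. If the data vanish on $(t,T)$, so does the solution.
\end{lemma}
\begin{proof}
In Steps 1 and 2 we assume $g\in L^2(0,T;H^1)$. We abbreviate $H^k_\pm=H^k(\Omega^+\cup\Omega^-)$.

\emph{Step 1: the fluid alone.} The flow $\chi_t$ of $U$ preserves volume, and $\chi_t\circ X(0)=X(t)$. The pull-back $v\mapsto(\nabla\chi_t)^{-1}v\circ\chi_t$ preserves $V$ and fixes the interface. It turns
\[
\dot\phi:=\partial_t\phi+(\nabla\phi)U-(\nabla U)\phi
\]
into the ordinary time derivative, which we denote by a prime. It turns $(\cdot,\cdot)$ and $a(t;\cdot,\cdot)+(\cdot,\cdot)$ into symmetric forms $\hat m$ and $\hat a$ that are smooth in $t$ and coercive on $L^2$ and $V$, respectively. In particular, $S$ and its derivative $\dot S$ in this frame are bounded from $H^{-1/2}(\Sigma)$ to $V$.

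For $k\in L^2(0,T;H^1)$ consider
\begin{equation}\label{fl}
-(\dot\phi_1,v)+a(t;\phi_1,v)+(\phi_1,v)=(k,v)\quad\forall v\in V,\qquad\phi_1(T)=0.
\end{equation}
Applying the Leray projection, we may assume $k(t)\in V$. In the fixed frame, $\zeta=k+\phi_1'$ satisfies $\hat m(\zeta,v)=\hat a(\phi_1,v)$. Differentiating this identity gives
\[
-\frac d{dt}\hat m(\zeta,v)+\hat a(\zeta,v)=\hat a(k,v)-\hat a'(\phi_1,v),\qquad\zeta(T)=0.
\]
The energy estimates for \eqref{fl} and for this equation bound $\phi_1$ and $\zeta$ in $L^2(t,T;V)$ by $k$. The computation is justified by Galerkin approximation in $V$, with $k$ approximated by smooth functions with values in the Galerkin spaces. Together with (P1) we obtain
\begin{equation}\label{fl2}
\|\dot\phi_1\|_{L^2(t,T;H^1)}+\|\phi_1\|_{L^2(t,T;H^3_\pm)}\ls\|k\|_{L^2(t,T;H^1)}.
\end{equation}

\emph{Step 2: the coupling.} We have $(\nabla\phi)^TU=\nabla(\phi\cdot U)-(\nabla U)^T\phi$, and gradients are orthogonal to $V$. So the first equation in \eqref{dual} is equivalent to
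\[
-(\dot\phi,v)+a(t;\phi,v)+(\phi,v)-\langle\psi,v\circ X\rangle=(g+\mathcal C\phi,v),
\]
where $\mathcal C\phi=\phi+(\nabla U-\nabla U^T)\phi+2\epsilon(\phi)(u-U)$. Since $u-U$ vanishes on $\Gamma(t)$, the operator $\mathcal C$ is bounded from $V\cap H^2_\pm$ to $H^1(\Omega)$.

Write $\phi=S\psi+\phi_1$ and substitute $\partial_t\psi=\cL(\phi\circ X)-\gamma$ in $\dot\phi$. Then \eqref{dual} becomes \eqref{fl} with
\[
k=g-S\gamma+\mathcal K(\psi,\phi_1),\qquad\mathcal K(\psi,\phi_1)=\mathcal C\phi+\dot S\psi+S\cL(\phi\circ X),
\]
together with
\[
-\partial_t\psi+\cL M\psi=\gamma-\cL(\phi_1\circ X).
\]
For $d\le3$ we have $H^3\subset W_6^2$, so $\|\cL(\phi_1\circ X)\|_{W_6^{-1/6}}\ls\|\phi_1\|_{H^3_\pm}$ by the trace theorem. Also $W_6^{-1/6}\subset H^{-1/2}$. Without $\mathcal K$ the system is triangular, and it is uniquely solvable by \eqref{fl2} and (P3). The term $\mathcal K$ is of lower order. Indeed, (P1) and Ehrling's lemma give, for every $\varepsilon>0$,
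\[
\|\mathcal K\|_{H^1}\ls\|\psi\|_{H^{1/2}}+\|\phi_1\|_{H^2_\pm}\le\varepsilon\big(\|\psi\|_{W_6^{5/6}}+\|\phi_1\|_{H^3_\pm}\big)+C_\varepsilon\big(\|\psi\|_{W_6^{-1/6}}+\|\phi_1\|_{H^1}\big).
\]
Let $\nu(t)$ be the sum of the left side of \eqref{fl2} and the $\cZ$-norm of $\psi$ on $(t,T)$. Since the terminal values vanish, the last bracket at time $t$ is $O(\nu(t))$. For small $\varepsilon$ we get
\[
\nu(t)^2\ls\int_t^T\big(\|g\|_{H^1}^2+\|\gamma\|_{W_6^{-1/6}}^2+\nu^2\big).
\]
Gronwall's inequality bounds $\nu(t)$ by the data on $(t,T)$. The same bound holds with $\theta\mathcal K$ in place of $\mathcal K$, $0\le\theta\le1$, so the method of continuity gives a solution.

By (P1), $\phi\in L^2(0,T;\cY)$. Moreover, $\dot\phi=\dot S\psi+S\partial_t\psi+\dot\phi_1\in L^2(0,T;H^1)\subset L^2(0,T;L^6)$, which also bounds $\partial_t\phi$. Finally, in each phase of the fixed frame, $L^2(0,T;W_6^2)\cap H^1(0,T;L^6)\subset C([0,T];B^1_{6,2})\subset C([0,T];W_6^1)$.

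\emph{Step 3: equal viscosities.} Let $\mu^+=\mu^-$ and $g\in L^2(0,T;L^6)$. Solve $-\partial_t\phi_0-\mu\Delta\phi_0=\mathbb Pg$ with $\phi_0(T)=0$, where $\mathbb P$ is the Leray projection. Maximal regularity of the heat equation bounds $\phi_0$ in $L^2(0,T;W_6^2(\Omega))\cap H^1(0,T;L^6)$. The pair $(\phi-\phi_0,\psi)$ must solve \eqref{dual} with the data $2\epsilon(\phi_0)u\in L^2(0,T;H^1)$ and $\gamma-\cL(\phi_0\circ X)\in L^2(0,T;W_6^{-1/6})$. This is the case already treated.
\end{proof}

\subsection{A priori error estimates}
We first show that the errors nearly satisfy the equation whose adjoint is \eqref{dual}. Put
\[
\rho_n=h+E_N+(\beta_nE_N)^{1/2}+(hD_n)^{1/2},\qquad\widetilde\rho_n=\beta_n+(\beta_nD_n)^{1/2}.
\]
It is essential that $\widetilde\rho_n$ multiplies only $[\phi]$, which has better integrability in time than $\|\phi\|_\cY$.

\begin{lemma}\label{resid}
We have $\|e^n-e^{n-1}\|_{W_{6/5}^{1/6}}\ls\rho_n$. For $t\in I_n$ and $\phi\in\cY(t)$,
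\begin{equation}\label{res}
\big|(R\dt w^n,\phi)+a(t;Rw^n,\phi)-(Rw^n,2\epsilon(\phi)u)+\langle\cL(\phi\circ X),e^n\rangle\big|\ls\rho_n\|\phi\|_\cY+\widetilde\rho_n[\phi].
\end{equation}
\end{lemma}
\begin{proof}
By interpolation, $H^1(\Sigma)\subset L^6(\Sigma)$ and Young's inequality, $\eta=e^n-e^{n-1}$ satisfies
\[
\|\eta\|_{W_{6/5}^{1/6}}\ls\|\eta\|_{L^{6/5}}^{5/6}\|\eta\|_{H^1}^{1/6}\ls\|\eta\|_{L^1}^{2/3}\|\eta\|_{H^1}^{1/3}\ls h^{-1/4}\|\eta\|_{L^1}+h^{1/2}\|\gs\eta\|_{L^2}.
\]
By \eqref{kin} this is at most $Ch^{3/4}(\beta_n+D_n^{1/2})+C(hE_N)^{1/2}\ls\rho_n$.

Next test \eqref{ee} with $v=\Pi\phi-z_h$ from Lemma~\ref{corr}. Since $\|g_v\|_{L^\infty}\ls[\phi]$, the right-hand side is $O(\beta_n[\phi])$. We compare the terms on the left with those in \eqref{res}, using \eqref{avg} and Lemma~\ref{ext}.

\emph{Inertia.} Both $\Pi\phi$ and $\overline\phi$ are exact for affine functions. Their difference is $O(h^{3/2}\|\phi\|_\cY)$, except in a layer of width $O(h)$ about $\Gamma(t)$, where it is $O(h\|\phi\|_\cY)$. By \eqref{z1} and $h^2\le\tau$,
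\[
|(\dt w^n,v)_h-(R\dt w^n,\phi)|\ls(hD_n)^{1/2}\|\phi\|_\cY+(\beta_nD_n)^{1/2}[\phi].
\]

\emph{Viscosity.} We have $a_h^{n-1}(w^n,v)-a(t;Rw^n,\phi)=(\nabla_hw^n,G)_h$ with $G=2\mu_h^{n-1}\epsilon_h(v)-\overline{2\mu\epsilon(\phi)}$. This function is $O([\phi])$ on $\mathcal S_n$ and $O(h^{1/2}\|\phi\|_\cY)$ elsewhere. By \eqref{Sn}, the difference has the same bound as the inertia term.

\emph{Convection.} The two convective terms in \eqref{ee} add up to
\[
c_h(\Pi u^{n-1};w^n,v)+c_h(w^n;\Pi u^n,v)+c_h(w^{n-1};w^n,v)-\tau c_h(\dt w^n;\Pi u^n,v).
\]
The last two terms are $O((E_N+(hD_n)^{1/2})\|\phi\|_\cY)$. In the first two we move the averages off $w^n$. They then equal $-(Rw^n,2\epsilon(\phi)u)+(w^n,G)_h$, where again $G$ is $O([\phi])$ on $\mathcal S_n$ and $O(h^{1/2}\|\phi\|_\cY)$ elsewhere.

\emph{Elasticity.} We make three replacements. Replacing $J_nv$ by $\phi\circ X(t)$ costs $CE_N^{1/2}(\beta_n+E_N)^{1/2}\|\phi\|_\cY$, by \eqref{z2} and \eqref{Wrel}. Replacing $\cW'(t_{n^*},\gs e^{n^*})$ by $\mathbb A(t)\gs e^{n^*}$ costs $C(E_N+\tau E_N^{1/2})\|\phi\|_\cY$, by \eqref{Wrel}. Replacing $e^{n^*}$ by $e^n$ costs $C\rho_n\|\phi\|_\cY$, because $\|\cL(\phi\circ X)\|_{W_6^{-1/6}}\ls\|\phi\|_\cY$.

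Adding these bounds gives \eqref{res}.
\end{proof}

\begin{lemma}\label{weakest}
Under the conditions of Lemma~\ref{energy},
\[
\mathcal E_N:=\Big(\sum_{n=1}^N\tau\big(\|e^n\|_{W_{6/5}^{1/6}}^2+\|Rw^n\|_{\cG'}^2\big)\Big)^{1/2}\ls\cA_N\qquad\text{and}\qquad\cB_N\ls\cA_N .
\]
\end{lemma}
\begin{proof}
Take data $g,\gamma$ of norm at most one in Lemma~\ref{dualreg} that vanish for $t>t_N$. On $I_n$, test the two equations in \eqref{dual} with $Rw^n$ and $e^n$. Integrate, add, and sum by parts, using $w^0=0$, $\phi(t_N)=0$ and $\psi(t_N)=0$. We obtain
\[
\sum_{n=1}^N\int_{I_n}\big((g,Rw^n)+\langle\gamma,e^n\rangle\big)dt=\mathrm I_1+\mathrm I_2+\mathrm I_3 .
\]
Here $\mathrm I_1$ is the time integral of the expression inside the absolute value in \eqref{res}, and
\begin{align*}
\mathrm I_2&=\sum_{n=1}^N\int_{I_n}\langle\psi,\dt e^n-Rw^n\circ X\rangle\,dt,\\
\mathrm I_3&=\langle\psi(0),e^0\rangle+\sum_{n=1}^N\int_{I_n}\big((R\dt w^n,\phi(t_{n-1})-\phi)+\langle\psi(t_{n-1})-\psi,\dt e^n\rangle\big)dt .
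\end{align*}
Lemma~\ref{energy} and H\"older's inequality give
\[
\Big(\sum_{n=1}^N\tau\rho_n^2\Big)^{1/2}\ls\cA_N,\qquad
\Big(\sum_{n=1}^N\tau\widetilde\rho_n^{\,4/3}\Big)^{3/4}\ls(\cA_N\cB_N)^{1/2}+(\cB_NE_N)^{1/2}\ls(\cA_N\cB_N)^{1/2}.
\]
The function $\|\phi\|_\cY$ is bounded in $L^2(0,T)$, while $[\phi]$ and $\|\psi\|_{L^\infty}$ are bounded in $L^4(0,T)$. So \eqref{res}, \eqref{kin} and Lemma~\ref{irr} yield
\[
|\mathrm I_1|+|\mathrm I_2|\ls\cA_N+(\cA_N\cB_N)^{1/2}.
\]
For the last term we use \eqref{Ze}, $\|e^0\|_{L^\infty}\ls h^2$, $\tau\|\dt w^n\|_{0,h}\le\rho_n$ and the first estimate of Lemma~\ref{resid}:
\[
|\mathrm I_3|\ls h^2+\sum_{n=1}^N\rho_n\int_{I_n}\big(\|\partial_t\phi\|_{L^2}+\|\partial_t\psi\|_{W_6^{-1/6}}\big)dt\ls\cA_N .
\]
Taking the supremum over the data gives $\mathcal E_N\ls\cA_N+(\cA_N\cB_N)^{1/2}$. By the definition of $\beta_n$, $\cB_N\ls h+\mathcal E_N$. Young's inequality now proves both assertions.
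\end{proof}

We can now remove the induction hypothesis and prove the main result.

\begin{theorem}\label{main}
Let Assumptions~\ref{A1} and~\ref{A2} hold, and let $(u_h^n,X_h^n)$ solve \eqref{ib1}--\eqref{ib2} with $\tau=\lambda h$. There are constants $C$ and $\lambda_0>0$ with the following property. Suppose that $0<\lambda\le1$ in case (I), or $0<\lambda\le\lambda_0$ in case (E). Then, for all sufficiently small $h$,
\begin{equation}\label{m1}
\Big(\sum_{t_n\le T}\tau\|X^n-X_h^n\|_{W_{6/5}^{1/6}(\Sigma)}^2\Big)^{1/2}+\Big(\sum_{t_n\le T}\tau\|u^n-Ru_h^n\|_{\cG'}^2\Big)^{1/2}\le Ch,
\end{equation}
where $\cG'=L^{6/5}(\Omega)^d$ if $\mu^+=\mu^-$ and $\cG'=H^{-1}(\Omega)^d$ otherwise. Moreover,
\begin{equation}\label{m2}
\max_{t_n\le T}\big(\|X^n-X_h^n\|_{H^1(\Sigma)}+\|u^n-Ru_h^n\|_{L^2(\Omega)}\big)+\Big(\sum_{t_n\le T}\tau\|u^n-Ru_h^n\|_{H^1(\Omega)}^2\Big)^{1/2}\le Ch^{1/2}.
\end{equation}
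The constant $C$ does not depend on $h$, on $\lambda$, or on how the interface cuts the grid.
\end{theorem}
\begin{proof}
Assume \eqref{H} for some $N$, and $\lambda K\le c_*$ in case (E). Lemma~\ref{weakest} applies with every $k\le N$ in place of $N$. Hence, for $0\le l<k\le N$ and with $\cA_0=h$,
\[
\cA_k\le\cA_l+(t_k-t_l)^{1/2}\cB_k\le\cA_l+C(t_k-t_l)^{1/2}\cA_k .
\]
So $\cA_k\le2\cA_l$ whenever $t_k-t_l\le(2C)^{-2}$. A bounded number of such steps covers $[0,t_N]$, and therefore $\cA_N\ls h$. By Lemmas~\ref{energy} and~\ref{weakest},
\begin{equation}\label{fin}
E_N+\mathcal E_N+\cB_N\ls h .
\end{equation}
From \eqref{kin} and \eqref{fin} we also get
\[
\|e^N\|_{L^1}^2\le\|e^0\|_{L^1}^2+\sum_{n=1}^N\tau\big(\|e^n\|_{L^1}+\|e^{n-1}\|_{L^1}\big)\|\dt e^n\|_{L^1}\ls h^{3/2}.
\]
Thus $E_N\le C_1h$ and $\|e^N\|_{L^1}\le C_1h^{3/4}$, with $C_1$ independent of $K$, $\lambda$ and $N$.

Choose $K=\max(1,C_1)$, then $\lambda_0=\min(1,c_*/K)$, and finally $h\le h_0(K,\lambda)$. With these choices \eqref{H} for $N$ implies \eqref{H} for $N+1$. It holds for $N=1$ by the choice of the initial values. So \eqref{fin} holds for all $t_N\le T$.

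It remains to write $Ru_h^n-u^n=Rw^n+(R\Pi u^n-u^n)$. By Lemma~\ref{grid}, the last term is $O(h)$ in $L^\infty$. Its gradient is bounded, and is $O(h)$ outside a layer of width $O(h)$, so the term is $O(h^{1/2})$ in $H^1$. Now \eqref{m1} and \eqref{m2} follow from \eqref{fin}.
\end{proof}

\begin{remark}
By \eqref{H2}, the computed interface also converges uniformly in space and time, with error $O(h^{0.49})$. Interpolation between \eqref{m1} and \eqref{m2} bounds the velocity error in $L^2(0,T;L^2(\Omega))$ by $Ch^{3/4}$. We do not claim that these two rates are sharp.
\end{remark}

\section{Conclusions}\label{s6}
We have proved that the fully discrete IB method is first-order accurate for two-phase Navier--Stokes flow with an unknown elastic interface. The result holds in two and three dimensions, for nonlinear elasticity and discontinuous viscosity, on the whole interval on which the solution is piecewise smooth.

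Some questions remain open. The first-order bound is proved in the integral norms of \eqref{m1}, not in the maximum norm, and we give no estimate for the pressure. In three dimensions the force is implicit and the energy is convex, because Lemma~\ref{inv} is two-dimensional. The threshold $h_0$ obtained from Lemma~\ref{irr} is very small, so the three-dimensional result is asymptotic in nature. The constants depend on the viscosity ratio. Finally, pure surface tension does not satisfy \eqref{W2} and is not covered.

\end{document}
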